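\documentclass[a4paper,10pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{exam}[subsection]{Example}

\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\Cat}{\mathrm{Cat}^{\mathrm{perf}}_\infty}
\newcommand{\Catc}{\mathrm{Cat}^{\mathrm{perf},\aleph_1}_\infty}
\newcommand{\Mot}{\mathcal{M}_{\mathrm{loc}}}
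\newcommand{\U}{\mathcal{U}}
\newcommand{\Spt}{\mathrm{Spt}}\newcommand{\Ab}{\mathrm{Ab}}
\newcommand{\id}{\mathrm{id}}\newcommand{\op}{\mathrm{op}}
\newcommand{\Q}{\mathbf{Q}}\newcommand{\Sph}{\mathbf{S}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\Funex}{\mathrm{Fun}_{\mathrm{ex}}}
\newcommand{\FunL}{\mathrm{Fun}^{\mathrm{L}}}
\DeclareMathOperator{\Fun}{Fun}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Calk}{Calk}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Every half-exact functor with countable values is a K-group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Brown representability theorem for stable $\infty$-categories which has a single axiom. A functor from countable stable $\infty$-categories to countable abelian groups is exact in the middle on Karoubi sequences if and only if it has the form $\K_0(\cK\otimes-)$ for a countable stable $\infty$-category $\cK$. The functor determines the localizing motive of $\cK$. It follows that every homology theory of stable $\infty$-categories lifts to spectra, and that a finitary localizing invariant is determined by its zeroth homotopy group. We also show that saturated stable $\infty$-categories are classified up to equivalence by their motives. The $\mathbf{C}$-linear analogue of the lifting theorem is false if the continuum hypothesis fails.
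\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A localizing invariant assigns a spectrum to every stable $\infty$-category in a homotopy coherent way. In practice one often sees much less: some abelian groups and an exact sequence. For homology theories of spaces, Brown \cite{Brown} and Adams \cite{Adams} showed that the groups and their long exact sequences always come from a spectrum. We prove the corresponding result for stable $\infty$-categories. Here a single group and exactness in a single spot are enough.

Write $\U:\Cat\to\Mot$ for the universal finitary localizing invariant of Blumberg, Gepner and Tabuada \cite{BGT}. Ramzi, Sosnilo and Winges \cite{RSW} proved that $\U$ is a Dwyer--Kan localization, and that it is also universal among $\aleph_1$-finitary localizing invariants. Efimov \cite{Efimov} proved that $\Mot$ is rigid, so that every finitary localizing invariant with values in spectra has the form $\K(\cK\otimes-)$. These descriptions start from an invariant which already takes values in a stable $\infty$-category. We remove that assumption, and so describe the objects of $\Mot$ in elementary terms.

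We need two definitions to state the result.

\begin{defn}
A \textbf{Karoubi sequence} is a cofiber sequence $\cA\to\cB\to\cQ$ in $\Cat$ whose first functor is fully faithful. An object of $\Cat$ is \textbf{countable} if its homotopy category is equivalent to a category with countably many morphisms.
\end{defn}

The countable categories are exactly the $\aleph_1$-compact ones. We denote the full subcategory they span by $\Catc$.

\begin{defn}
A functor $h$ from $\Catc$ or $\Cat$ to abelian groups is \textbf{half-exact} if the sequence $h(\cA)\to h(\cB)\to h(\cQ)$ is exact at $h(\cB)$ for every Karoubi sequence in its domain.
\end{defn}

\begin{exam}
For every $\cK\in\Cat$, the functor $\cC\mapsto\K_0(\cK\otimes\cC)$ is half-exact and preserves filtered colimits. The functor $\prod_{\mathbf N}\K_0$ is half-exact but does not preserve direct sums.
\end{exam}

\begin{thm}\label{thm:main}
Let $h:\Catc\to\Ab$ be a functor.
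\begin{enumerate}
\item The functor $h$ is half-exact and has countable values if and only if $h\cong\K_0(\cK\otimes-)$ for a countable $\cK$.
\item The functor $h$ is half-exact and preserves countable direct sums if and only if $h\cong\K_0(\cK\otimes-)$ for some $\cK\in\Cat$.
\item Every natural transformation $\K_0(\cK\otimes-)\to\K_0(\cK'\otimes-)$ on $\Catc$ is induced by a morphism $\U(\cK)\to\U(\cK')$. This morphism is an equivalence if and only if the transformation is an isomorphism.
\end{enumerate}
\end{thm}

Thus equivalence classes of $\aleph_1$-compact motives correspond bijectively to isomorphism classes of half-exact functors with countable values. Part (1) assumes no boundary maps and no compatibility with colimits. These are all consequences, as are the higher and negative groups and the lift to spectra.

The central step is Proposition~\ref{prop:embedding}. It constructs, for every $\cC$, a functor from $\cC$ to a Calkin category which \emph{every} half-exact functor sends to an injection. The construction uses Grayson's binary complexes \cite{Grayson} in the stable form of \cite{KW} and \cite[Appendix~A]{RSW}. It plays the role of the Toeplitz extension in Cuntz's proof of Bott periodicity for half-exact functors of $C^*$-algebras \cite{Cuntz}. We combine it with Efimov's computation of morphisms into Calkin categories, as in the proof of \cite[Theorem~6.21]{RSW}, to show that half-exact functors factor through motives. Since $\Mot$ is not compactly generated \cite{Ramzi}, the representability theorem of Adams and Neeman \cite{Neeman} does not apply to it directly. We use dualizability to reduce to that theorem.

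Theorem~\ref{thm:main} has the following applications and complements.

\subsubsection{Homology theories lift to spectra}
A \textbf{homology theory} is a sequence of functors $h_n:\Cat\to\Ab$, $n\in\mathbf Z$, which preserve filtered colimits, together with boundary maps $\partial:h_n(\cQ)\to h_{n-1}(\cA)$ which are natural in Karoubi sequences and give long exact sequences.

\begin{thm}\label{thm:homology}\leavevmode
\begin{enumerate}
\item Every half-exact functor $\Cat\to\Ab$ which preserves filtered colimits is $\pi_0$ of a finitary localizing invariant with values in spectra. This invariant is unique up to equivalence.
\item Every homology theory is isomorphic, compatibly with boundary maps, to $\K_*(\cK\otimes-)$ for some $\cK\in\Cat$.
\end{enumerate}
\end{thm}

It is shown in \cite[Appendix~A]{RSW} that a given map of localizing invariants is an equivalence if it is one on $\pi_0$. The uniqueness in (1) requires no map of spectra to be given. Theorem~\ref{thm:homology} depends on the countability of the base: Appendix~\ref{app:fields} shows that its linear analogue fails over every algebraically closed field of cardinality at least $\aleph_2$.

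\subsubsection{A universal property of the homotopy category}
The next result is an analogue of Higson's characterization of E-theory \cite{Higson}.

\begin{thm}\label{thm:universal}
Let $F$ be a functor from $\Catc$ to an ordinary additive category $\cX$ such that $\Hom_\cX(X,F(-))$ is half-exact for all $X\in\cX$. Then $F$ factors essentially uniquely through $\U:\Catc\to\mathrm{h}\Mot^{\aleph_1}$, which is itself such a functor.
\end{thm}

This applies, for instance, when $\cX$ is a triangulated category with no enhancement and $F$ sends Karoubi sequences to pairs of maps which extend to exact triangles.

\subsubsection{Uniqueness of the coefficient category}
In Theorem~\ref{thm:main} only the motive of $\cK$ is unique. The category itself becomes unique within a suitable class, much as in the Kirchberg--Phillips classification of $C^*$-algebras by KK-theory \cite{Phillips}. Fix an uncountable cardinal $\kappa$ with $\kappa^{<\kappa}=\kappa$. An inaccessible cardinal will do, and so will $\aleph_1$ under the continuum hypothesis.

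We call $\cK\in\Cat$ \textbf{saturated} if it is $\kappa^+$-compact and has the following property: for every fully faithful motivic equivalence $\cA\to\cB$ of $\kappa$-compact categories, every fully faithful functor $\cA\to\cK$ extends to a fully faithful functor $\cB\to\cK$.

\begin{thm}\label{thm:saturated}
Every $\kappa^+$-compact motive is the motive of a saturated category. If $\cK$ and $\cK'$ are saturated, then every equivalence $\U(\cK)\simeq\U(\cK')$ is induced by an equivalence $\cK\simeq\cK'$.
\end{thm}

These are classification results, and they rest on the theorems of \cite{RSW} and \cite{Efimov} recalled in Section~\ref{sec:half}. They fall short of a computation of $\Mot$. In particular, they decide neither the K\"unneth formula for topological K-theory of dg categories nor the lattice conjecture of \cite{Blanc}.

\subsection{Notation}
\begin{itemize}
\item The objects of $\Cat$ are small idempotent complete stable $\infty$-categories, which we often just call categories. All functors between them are exact. A \textbf{motivic equivalence} is a functor inverted by $\U$.
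\item We write $\Spt$ for spectra, $\map$ for mapping spectra and $\cX^\kappa$ for the $\kappa$-compact objects of $\cX$. We write $\K$ for nonconnective K-theory and for the functor it induces on $\Mot$.
\item We set $C\cA=\Ind(\cA)^{\aleph_1}$, and $\Calk(\cA)$ is the Karoubi quotient $C\cA/\cA$.
\item An additive functor from a stable $\infty$-category to $\Ab$ is \textbf{homological} if it sends cofiber sequences to sequences which are exact in the middle.
\end{itemize}

\section{Half-exact functors}\label{sec:half}

We begin with the known results on motives that we use.

\begin{thm}[Ramzi--Sosnilo--Winges]\label{thm:RSW}
Let $\kappa$ be a regular uncountable cardinal.
\begin{enumerate}
\item The functor $\U$ is symmetric monoidal and is a Dwyer--Kan localization at the motivic equivalences. Every morphism $\U(\cC)\to\U(\cD)$ has the form $\U(t)^{-1}\U(g)$ with $t$ a motivic equivalence.
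\item Fully faithful functors are stable under pushout, and $\U$ preserves pushouts along them. Every functor factors as a fully faithful functor followed by a motivic equivalence which has a section.
\item A category is $\kappa$-compact if and only if its homotopy category is equivalent to one with fewer than $\kappa$ morphisms. Such categories are closed under thick subcategories and Karoubi quotients.
\item The $\infty$-category $\Mot$ is $\kappa$-compactly generated, and $\U$ restricts to a Dwyer--Kan localization $(\Cat)^\kappa\to\Mot^\kappa$ at the motivic equivalences.
\item Every motivic equivalence is a $\kappa$-filtered colimit of motivic equivalences of $\kappa$-compact categories. A functor on $\Mot$ preserves $\kappa$-filtered colimits if its composite with $\U$ does.
\end{enumerate}
\end{thm}

See Theorems~1.5 and~2.6, Propositions~2.8, 3.4 and~5.1, Corollary~3.7 and Lemmas~5.4 and~5.5 of \cite{RSW}. The motivic equivalence in (2) is the projection from a lax pullback, with section $d\mapsto(d,0)$. By (1) and (2), every cofiber sequence of motives is equivalent to the image of a Karoubi sequence.

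\begin{thm}[{Efimov \cite[Theorems~0.1 and~0.4]{Efimov}}]\label{thm:Efimov}\leavevmode
\begin{enumerate}
\item The $\infty$-category $\Mot$ is rigid. In particular it is dualizable, and $M\mapsto\K(M\otimes-)$ is an equivalence $\Mot\simeq\FunL(\Mot,\Spt)$.
\item For countable $\cA$ and arbitrary $\cB$ there is a natural isomorphism
\[
\K_0(\Funex(\cA,\Calk^2(\cB)))\cong\pi_0\Map_{\Mot}(\U(\cA),\Sigma^2\U(\cB)).
\]
\end{enumerate}
\end{thm}

We also use the standard fact that the functors $C$, $\Calk$ and $-\otimes\cC$ preserve Karoubi sequences; see \cite[Section~9]{BGT} and the proof of \cite[Lemma~4.1]{RSW}.

\begin{lem}\label{lem:additive}
Let $h$ be half-exact.
\begin{enumerate}
\item Let $\cA\xrightarrow{i}\cB\xrightarrow{p}\cQ$ be a Karoubi sequence. Suppose there are functors $r$ and $j$ with $ri\simeq\id$, $pj\simeq\id$ and $rj\simeq0$. Then $h(ir)+h(jp)=\id$. In particular, $h$ preserves finite products.
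\item The assignment $F\mapsto h(F)$ defines a homomorphism
\[
\K_0(\Funex(\cC,\cD))\to\Hom(h(\cC),h(\cD)).
\]
\end{enumerate}
\end{lem}
\begin{proof}
The sequence $0\to0\to0$ shows that $h(0)=0$. For $x\in h(\cB)$, the element $x-h(jp)x$ is killed by $h(p)$, so it equals $h(i)y$ for some $y$. Applying $h(r)$ gives $y=h(r)x$. This proves (1).

Now let $\cB$ be the category of cofiber sequences $x\to y\to z$ in $\cD$. Let $r$ and $p$ evaluate at $x$ and $z$, and put $i(x)=(x\to x\to0)$ and $j(z)=(0\to z\to z)$. Composing the identity in (1) with evaluation at $y$ gives $h(\mathrm{ev}_y)=h(r)+h(p)$. Hence $h(F)=h(F')+h(F'')$ for every cofiber sequence $F'\to F\to F''$ of functors.
\end{proof}

\begin{lem}\label{lem:extend}
Restriction is an equivalence from half-exact functors on $\Cat$ which preserve $\aleph_1$-filtered colimits to half-exact functors on $\Catc$.
\end{lem}
\begin{proof}
Since $\Cat=\Ind_{\aleph_1}(\Catc)$, it suffices to write each Karoubi sequence $\cA\to\cB\to\cQ$ as an $\aleph_1$-filtered colimit of countable ones. As in the proof of \cite[Lemma~4.8]{RSW}, take the sequences $\cA\cap\cB'\to\cB'\to\cB'/(\cA\cap\cB')$, where $\cB'$ runs through the countable thick subcategories of $\cB$.
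\end{proof}

The next lemma explains why Theorem~\ref{thm:main}(1) needs no hypothesis on colimits. It uses the classical almost disjoint family given by the branches of a binary tree.

\begin{lem}\label{lem:automatic}
A half-exact functor $h:\Catc\to\Ab$ with countable values preserves countable direct sums.
\end{lem}
\begin{proof}
Let $\cC_\bullet$ be a sequence of countable categories. The map $\bigoplus_nh(\cC_n)\to h(\bigoplus_n\cC_n)$ is injective, as one sees by projecting to the summands. Let $Q(\cC_\bullet)$ be its cokernel. This is functorial in $\cC_\bullet$. If $F_n:\cC_n\to\cD_n$ is zero for almost all $n$, then $\bigoplus_nF_n$ factors through a finite subsum of the target, so $Q(F_\bullet)=0$.

Let $\cD_n$ be the product of copies of $\cC_n$ indexed by $\{0,1\}^n$. The initial segments of a sequence $b\in\{0,1\}^{\mathbf N}$ determine an inclusion $i_b:\cC_\bullet\to\cD_\bullet$ and a projection $r_b:\cD_\bullet\to\cC_\bullet$. We have $r_bi_b=\id$. For $b\neq b'$, almost all components of $r_bi_{b'}$ vanish, so $Q(r_bi_{b'})=0$. A nonzero $x\in Q(\cC_\bullet)$ would therefore give uncountably many distinct elements $Q(i_b)x$ of $Q(\cD_\bullet)$. But this group is countable.
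\end{proof}

\section{Embedding into Calkin categories}\label{sec:embedding}

A half-exact functor does not come with boundary maps. The following category is a substitute for them.

\begin{lem}\label{lem:P}
Let $\cA\to\cB\to\cQ$ be a Karoubi sequence, and let $\cP$ be the kernel of $C\cB\to\Calk(\cQ)$. The functors $C\cB\to C\cQ$ and $C\cB\to\Calk(\cB)$ restrict to Karoubi sequences
\[
C\cA\to\cP\xrightarrow{\ \pi\ }\cQ
\qquad\text{and}\qquad
\cB\to\cP\xrightarrow{\ c\ }\Calk(\cA).
\]
\end{lem}
\begin{proof}
The kernel of $\Calk(\cB)\to\Calk(\cQ)$ is $\Calk(\cA)$, so $\cP$ is the preimage of $\Calk(\cA)$ in $C\cB$. The Verdier quotient of $\cP$ by $\cB$ is a full subcategory of that of $C\cB$ by $\cB$, so it embeds in $\Calk(\cA)$. It contains the image of $C\cA$, which is dense. The other sequence is obtained in the same way, since $\cP$ is also the preimage of $\cQ\subseteq C\cQ$ and contains $\cB$.
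\end{proof}

Let $\cF$ be the category of sequences $X_0\to X_1\to\cdots$ of finite spectra in which almost all maps are equivalences. Put $X_m=0$ for $m<0$, and write $X_\infty$ for the colimit. The cofibers $\gr_nX=X_n/X_{n-1}$ define a functor $\gr$ to $\cG=\bigoplus_{\mathbf N}\Spt^\omega$. The category of binary complexes is the pullback
\[
\cT=\cF\times_\cG\cF .
\]
Its objects are pairs $(X,Y)$ with an equivalence $\gr X\simeq\gr Y$. Define
\[
p=(p_1,p_2):\cT\to\Spt^\omega\times\Spt^\omega,\qquad(X,Y)\mapsto(X_\infty,Y_\infty),
\]
and let $\cL$ be the kernel of $p$. The next lemma isolates what we need from \cite[Appendix~A]{RSW}. The summation argument in its second part is attributed there to Efimov.

\begin{lem}\label{lem:binary}\leavevmode
\begin{enumerate}
\item The sequence $\cL\to\cT\xrightarrow{p}\Spt^\omega\times\Spt^\omega$ is a Karoubi sequence.
\item We have $[p_1]=[p_2]$ in $\K_0(\Funex(\cT,\Spt^\omega))$.
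\end{enumerate}
\end{lem}
\begin{proof}
The shift $(\sigma X)_m=X_{m-1}$ acts on $\cT$, and $p\sigma\simeq p$. Let $T=(X,Y)$ and $T'=(X',Y')$ be objects of $\cT$, and choose $n$ such that $X'$ and $Y'$ are constant from index $n-1$ on. Then $\gr\sigma^nX$ and $\gr X'$ have disjoint supports. Moreover, $\map(\sigma^nX,X')\simeq\map(X_\infty,X'_\infty)$, and likewise for $Y$. Hence $p$ induces an equivalence
\[
\map(\sigma^nT,T')\simeq\map(pT,pT').
\]
Apply this to a morphism $\varphi:pT\to pT'$ and to the identity of $pT$, with $n$ large. We obtain morphisms $a:\sigma^nT\to T'$ and $b:\sigma^nT\to T$ with $\varphi=p(a)p(b)^{-1}$. So the functor $\bar p$ induced on the Verdier quotient of $\cT$ by $\cL$ is full on homotopy categories. It is conservative by construction.

These two properties make $\bar p$ faithful. Indeed, let $u$ be a morphism with $\bar p(u)=0$, and let $v$ be the map from its target to its cofiber. Then $\bar p(v)$ has a retraction, which lifts to a morphism $r$. The composite $rv$ is an equivalence and $vu=0$, so $u=0$. Finally, the image of $p$ contains the generator $(\Sph,\Sph)$. This proves (1).

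For (2), put $R_n(X)=X_\infty/X_{n-1}$ for $n\geq0$. For each $X$, almost all $R_n(X)$ vanish. Summing the cofiber sequences $\gr_n\to R_n\to R_{n+1}$ therefore gives a cofiber sequence
\[
\bigoplus_{n\geq0}\gr_n\to\bigoplus_{n\geq0}R_n\to\bigoplus_{n\geq1}R_n
\]
in $\Funex(\cF,\Spt^\omega)$. Thus $[R_0]=[\bigoplus_n\gr_n]$. We have $R_0(X)=X_\infty$, and the composites of $\gr$ with the two projections $\cT\to\cF$ are equivalent.
\end{proof}

\begin{prop}\label{prop:embedding}
For every $\cC\in\Cat$ there is a functor
\[
e_\cC:\cC\to\Calk(\cL\otimes\cC)
\]
such that $h(e_\cC)$ is injective for every half-exact functor $h:\Cat\to\Ab$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:binary}(1), the essential image of $C\cT\to C(\Spt^\omega\times\Spt^\omega)$ is a dense full stable subcategory. It is closed under countable sums, hence under retracts. So there is an object $w\in C\cT$ with image $(\Sph,0)$.

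Apply Lemma~\ref{lem:P} to the Karoubi sequence $\cL\otimes\cC\to\cT\otimes\cC\to\cC\times\cC$. We obtain a Karoubi sequence
\[
\cT\otimes\cC\xrightarrow{\ i\ }\cP\xrightarrow{\ c\ }\Calk(\cL\otimes\cC)
\]
and a functor $\pi:\cP\to\cC\times\cC$ with $\pi i\simeq(p_1\otimes\cC,p_2\otimes\cC)$. The external product with $w$ is a functor $\cC\to C(\cT\otimes\cC)$ whose composite with the projection to $C(\cC\times\cC)$ is $(\id,0)$. It is thus a functor $s:\cC\to\cP$ with $\pi s\simeq(\id,0)$. Put $e_\cC=cs$.

Suppose that $h(e_\cC)x=0$. By half-exactness, $h(s)x=h(i)y$ for some $y\in h(\cT\otimes\cC)$. Applying the two components of $\pi$ gives
\[
x=h(p_1\otimes\cC)y\qquad\text{and}\qquad0=h(p_2\otimes\cC)y .
\]
The right-hand sides agree by Lemmas~\ref{lem:binary}(2) and~\ref{lem:additive}(2). So $x=0$.
\end{proof}

\begin{cor}\label{cor:embedding}
For every $\cC\in\Cat$ there are a category $\cB$ and a functor $e:\cC\to\Calk^2(\cB)$ such that $h(e)$ is injective for every half-exact $h:\Cat\to\Ab$.
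\end{cor}
\begin{proof}
Take $e=\Calk(e_{\cL\otimes\cC})\circ e_\cC$, and apply Proposition~\ref{prop:embedding} to the half-exact functors $h$ and $h\circ\Calk$.
\end{proof}

\section{Half-exact functors are motivic}\label{sec:motivic}

\begin{thm}\label{thm:motivic}
Let $h:\Cat\to\Ab$ be half-exact and preserve $\aleph_1$-filtered colimits. Then $h$ inverts motivic equivalences. The induced functor $\bar h:\Mot\to\Ab$ is homological and preserves $\aleph_1$-filtered colimits.
\end{thm}
\begin{proof}
Let $f:\cC\to\cD$ be a motivic equivalence. We first show that $h(f)$ is injective. By Theorem~\ref{thm:RSW}(5) we may assume that $\cC$ and $\cD$ are countable. Choose $e:\cC\to\Calk^2(\cB)$ as in Corollary~\ref{cor:embedding}. By Theorem~\ref{thm:Efimov}(2), the map
\[
f^*:\K_0(\Funex(\cD,\Calk^2(\cB)))\to\K_0(\Funex(\cC,\Calk^2(\cB)))
\]
is bijective. Every class in $\K_0$ of a stable $\infty$-category is the class of an object, so there is a functor $g$ with $[gf]=[e]$. Lemma~\ref{lem:additive} gives $h(g)h(f)=h(e)$. Hence $h(f)$ is injective.

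In particular $h(\cQ)=0$ whenever $\U(\cQ)\simeq0$, since $\cQ\to0$ is then a motivic equivalence.

For surjectivity, write $f=ri$ as in Theorem~\ref{thm:RSW}(2). The map $h(r)$ is surjective because $r$ has a section. The functor $i$ is a fully faithful motivic equivalence, so $h$ vanishes on its Karoubi quotient. By half-exactness, $h(i)$ is surjective.

Thus $h\cong\bar h\circ\U$. The functor $\bar h$ is additive by Lemma~\ref{lem:additive}. It is homological because cofiber sequences of motives come from Karoubi sequences. It preserves $\aleph_1$-filtered colimits by Theorem~\ref{thm:RSW}(5).
\end{proof}

\begin{cor}\label{cor:motivic}
Composition with $\U$ is an equivalence from homological functors $\Mot\to\Ab$ which preserve direct sums and $\aleph_1$-filtered colimits to half-exact functors $\Catc\to\Ab$ which preserve countable direct sums.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:extend} and Theorems~\ref{thm:RSW}(1) and~\ref{thm:motivic}, it remains to show that $\bar h$ preserves direct sums if $h$ preserves countable direct sums of countable categories. By Theorem~\ref{thm:RSW}(4), the functor $\bar h$ preserves countable sums of $\aleph_1$-compact motives. Given arbitrary motives $X_n$, write $X_n=\colim_{j\in J_n}X_{n,j}$, where $J_n$ is $\aleph_1$-filtered and each $X_{n,j}$ is $\aleph_1$-compact. The product $\prod_nJ_n$ is $\aleph_1$-filtered and its projections are cofinal. So $\bigoplus_nX_n$ is the $\aleph_1$-filtered colimit of the motives $\bigoplus_nX_{n,j_n}$, and $\bar h$ preserves all countable sums. An arbitrary sum is the $\aleph_1$-filtered colimit of its countable subsums.
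\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Each functor $\Hom_\cX(X,F(-))$ inverts motivic equivalences by Lemma~\ref{lem:extend} and Theorem~\ref{thm:motivic}. By the Yoneda lemma, so does $F$. Now apply Theorem~\ref{thm:RSW}(4). The functor $\U$ satisfies the hypothesis because it sends Karoubi sequences to fiber sequences.
\end{proof}

\section{Representability}\label{sec:representability}

We use the following form of the theorem of Brown and Adams.

\begin{thm}[Neeman, Krause]\label{thm:Neeman}
Let $\cA$ be a countable stable $\infty$-category. Every homological functor $\Ind(\cA)\to\Ab$ which preserves direct sums is isomorphic to $\pi_0E$ for some $E\in\FunL(\Ind(\cA),\Spt)$. For $E,E'\in\FunL(\Ind(\cA),\Spt)$, every natural transformation $\pi_0E\to\pi_0E'$ is induced by a morphism $E\to E'$.
\end{thm}

Indeed, by \cite[Section~2]{Krause} such homological functors correspond to their restrictions to $\cA$. One then applies \cite[Theorem~5.1]{Neeman} to $\Ind(\cA^\op)\simeq\FunL(\Ind(\cA),\Spt)$.

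\begin{lem}\label{lem:retract}
There are a countable category $\cA$ and colimit-preserving functors $q:\Ind(\cA)\to\Mot$ and $s:\Mot\to\Ind(\cA)$ with $qs\simeq\id$. Moreover, $\Mot$ is generated as a localizing subcategory by one $\aleph_1$-compact object.
\end{lem}
\begin{proof}
Call a space countable if it has countably many components and countable homotopy groups. The category $\cC_0=\Fun(\Delta^1,\Spt^\omega)$ corepresents the functor $\cD\mapsto\Fun(\Delta^1,\cD)^\simeq$ on $\Cat$. This functor is conservative and preserves filtered colimits. So $\Cat$ is compactly generated, and the subcategory $\cX$ of compact objects is generated by $\cC_0$ under finite colimits and retracts.

If $\cD$ is countable, then so is the space $\Map(\cC_0,\cD)$. Countable spaces are closed under finite limits and retracts, so all mapping spaces of $\cX$ are countable. It follows that closing $\cC_0$ under finite colimits and retracts produces only countably many equivalence classes. The compact objects of $\Fun(\cX^\op,\Spt)$ therefore form a countable category $\cA$.

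The functor $y:\Cat\to\Ind(\cA)$ given by $\cC\mapsto\Sigma^\infty_+\Map(-,\cC)$ is the universal finitary functor to a stable presentable $\infty$-category. Let $q$ be the Bousfield localization of $\Ind(\cA)$ which kills $y(0)$ and sends the image of each countable Karoubi sequence to a cofiber sequence. Every Karoubi sequence is a filtered colimit of countable ones, so $qy$ has the universal property of $\U$. We identify the target of $q$ with $\Mot$. It is generated by the sum of the motives $\U(\cC)$ over the equivalence classes in $\cX$, and this sum is $\aleph_1$-compact.

Since $\Mot$ is dualizable, composition with $q$ identifies with
\[
\Mot^\vee\otimes q:\FunL(\Mot,\Ind(\cA))\to\FunL(\Mot,\Mot).
\]
This is again a Bousfield localization, so it is essentially surjective. Let $s$ be a preimage of the identity.
\end{proof}

\begin{prop}\label{prop:Adams}
Every homological functor $H:\Mot\to\Ab$ which preserves direct sums is isomorphic to $\K_0(M\otimes-)$ for some motive $M$. Every natural transformation $\K_0(M\otimes-)\to\K_0(M'\otimes-)$ is induced by a morphism $M\to M'$.
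\end{prop}
\begin{proof}
Let $q$ and $s$ be as in Lemma~\ref{lem:retract}. By Theorem~\ref{thm:Neeman} we have $Hq\cong\pi_0E$ for a colimit-preserving functor $E$. Then $H\cong Hqs\cong\pi_0(Es)$.

Let $E,E'\in\FunL(\Mot,\Spt)$, and let $\theta:\pi_0E\to\pi_0E'$ be natural. Then $\theta q$ lifts to a morphism $t:Eq\to E'q$. Under the equivalence $qs\simeq\id$, the morphism $ts$ induces $\theta$. Both claims now follow from Theorem~\ref{thm:Efimov}(1).
\end{proof}

\begin{lem}\label{lem:countable}
Let $M$ be a motive such that $\K_0(M\otimes\U(\cC))$ is countable for every countable $\cC$. Then $M$ is the motive of a countable category.
\end{lem}
\begin{proof}
A tensor product of countable categories is countable, since it has countably many generators and the mapping spectra between them have countable homotopy groups. In particular it has countable $\K_0$.

Let $G$ be an $\aleph_1$-compact generator of $\Mot$, and put $A(X)=\pi_*\K(X\otimes G)$. Each shift of $G$ is the motive of a countable category by Theorem~\ref{thm:RSW}(4). So $A(X)$ is countable if $X$ is $\aleph_1$-compact, and also if $X=M$.

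The functor $A$ preserves filtered colimits, and $M$ is an $\aleph_1$-filtered colimit of $\aleph_1$-compact motives. We can therefore choose a sequence $M_0\to M_1\to\cdots$ of $\aleph_1$-compact motives over $M$ such that $A(M_0)\to A(M)$ is surjective and the kernel of $A(M_n)\to A(M)$ vanishes in $A(M_{n+1})$. Its colimit $M_\infty$ is $\aleph_1$-compact, and $A(M_\infty)\to A(M)$ is bijective. Let $N$ be the cofiber of $M_\infty\to M$. The functor $\K(N\otimes-)$ vanishes on $G$, hence everywhere, so $N\simeq0$ by Theorem~\ref{thm:Efimov}(1). We conclude by Theorem~\ref{thm:RSW}(4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The functors $\K_0(\cK\otimes-)$ have the stated properties. Conversely, let $h$ be half-exact and preserve countable direct sums. Corollary~\ref{cor:motivic} and Proposition~\ref{prop:Adams} give $h\cong\K_0(M\otimes\U(-))$. Writing $M\simeq\U(\cK)$ proves (2). Part (1) follows from (2) and Lemmas~\ref{lem:automatic} and~\ref{lem:countable}.

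A natural transformation as in (3) extends uniquely to $\Mot$ by Corollary~\ref{cor:motivic}. By Proposition~\ref{prop:Adams} it is induced by a morphism $\varphi:\U(\cK)\to\U(\cK')$. If the transformation is invertible, then $\K_0(\varphi\otimes\Sigma^nX)$ is invertible for every motive $X$ and every integer $n$. Then $\K(\varphi\otimes-)$ is an equivalence, and so is $\varphi$ by Theorem~\ref{thm:Efimov}(1). The converse is clear.
\end{proof}

To pass to homology theories, we only have to keep track of boundary maps.

\begin{proof}[Proof of Theorem~\ref{thm:homology}]
Part (1) follows from Lemma~\ref{lem:extend}, Theorem~\ref{thm:main} and Theorem~\ref{thm:Efimov}(1).

Let $(h_*,\partial)$ be a homology theory. By Lemma~\ref{lem:additive}(2) and the Eilenberg swindle, $h_*(C\cA)=0$. So the boundary map of $\cA\to C\cA\to\Calk(\cA)$ is a natural isomorphism $\delta:h_n(\Calk(\cA))\to h_{n-1}(\cA)$. We claim that $\delta$ determines $\partial$.

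Let $\cA\to\cB\to\cQ$ be a Karoubi sequence, with $\cP$, $\pi$ and $c$ as in Lemma~\ref{lem:P}. The long exact sequence shows that $h_n(\pi)$ is an isomorphism. The inclusions of $\cB$ and $C\cA$ into $\cP$ induce functors
\[
j:\cQ\to\cP/\cA\qquad\text{and}\qquad j':\Calk(\cA)\to\cP/\cA,
\]
while $\pi$ and $c$ descend to functors $\bar\pi$ and $\bar c$ on $\cP/\cA$. The pair $(j,\bar c)$ is a Karoubi sequence, and we have $\bar\pi j\simeq\id$, $\bar cj'\simeq\id$ and $\bar\pi j'\simeq0$. By Lemma~\ref{lem:additive}(1), the image of $x\in h_n(\cP)$ in $h_n(\cP/\cA)$ is $h_n(j\pi)x+h_n(j'c)x$. The boundary map of $\cA\to\cP\to\cP/\cA$ kills this element. By naturality of boundary maps,
\[
\partial=-\delta\circ h_n(c)\circ h_n(\pi)^{-1},
\]
which proves the claim.

By Theorem~\ref{thm:motivic}, the functors $h_n$ descend to $\Mot$. Since $\U\circ\Calk\simeq\Sigma\circ\U$, the maps $\delta$ descend to isomorphisms $\bar h_n\circ\Sigma\cong\bar h_{n-1}$. The same applies to the homology theory $\K_*(\cK\otimes-)$. Choose an isomorphism $h_0\cong\K_0(\cK\otimes-)$. As $\Sigma$ is invertible, it extends uniquely to isomorphisms $h_n\cong\K_n(\cK\otimes-)$ which commute with $\delta$. By the claim, they commute with $\partial$.
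\end{proof}

\section{Saturated categories}\label{sec:saturated}

Fix an uncountable cardinal $\kappa$ with $\kappa^{<\kappa}=\kappa$; such a cardinal is regular. We prove Theorem~\ref{thm:saturated} by the back-and-forth method of Fra\"iss\'e and J\'onsson \cite{Jonsson}. The point is that a saturated category also solves extension problems in which the map on motives is prescribed.

\begin{lem}\label{lem:extension}
Let $\cK$ be saturated. Let $\cA\to\cA'$ and $f:\cA\to\cK$ be fully faithful, with $\cA$ and $\cA'$ $\kappa$-compact. Let $\varphi:\U(\cA')\to\U(\cK)$ be a morphism under $\U(\cA)$. Then $f$ extends to a fully faithful functor $f':\cA'\to\cK$ such that $\U(f')\simeq\varphi$ under $\U(\cA)$.
\end{lem}
\begin{proof}
The motives of $\cA$ and $\cA'$ are $\kappa$-compact. So $\varphi$ factors under $\U(\cA)$ through $\U(\cK_0)$, for some $\kappa$-compact thick subcategory $\cK_0\subseteq\cK$ containing the image of $f$. The pushout $\cD=\cA'\amalg_\cA\cK_0$ is $\kappa$-compact and contains $\cA'$ and $\cK_0$ as full subcategories. Since $\U$ preserves this pushout, $\varphi$ defines a retraction $\rho:\U(\cD)\to\U(\cK_0)$.

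By Theorem~\ref{thm:RSW}(1) and (2), there are a fully faithful functor $g:\cD\to\cB$ and an equivalence $u:\U(\cB)\simeq\U(\cK_0)$ with $u\circ\U(g)\simeq\rho$. We may take $\cB$ to be $\kappa$-compact. Indeed, $\U(\cB)$ is $\kappa$-compact, and it is the colimit of the motives of the $\kappa$-compact thick subcategories of $\cB$ containing $\cD$. By \cite[Lemma~5.8]{RSW} and its proof, one of these maps to $\U(\cB)$ by an equivalence.

The restriction $g_0:\cK_0\to\cB$ satisfies $\U(g_0)\simeq u^{-1}$. So $g_0$ is a fully faithful motivic equivalence, and the retractions $\U(g_0)^{-1}\U(g)$ and $\rho$ are homotopic. They are even homotopic under $\U(\cK_0)$, because the restriction map
\[
\map(\U(\cD),\U(\cK_0))\to\map(\U(\cK_0),\U(\cK_0))
\]
has a section. By saturation, the inclusion $\cK_0\subseteq\cK$ extends along $g_0$ to a fully faithful functor $\cB\to\cK$. The composite $\cA'\to\cD\to\cB\to\cK$ is the required extension.
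\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:saturated}]
A $\kappa^+$-compact motive is the motive of a $\kappa^+$-compact category $\cC$. A $\kappa$-compact category is presented by a simplicial set with fewer than $\kappa$ simplices. So, up to equivalence, there are at most $\kappa^{<\kappa}=\kappa$ extension problems $\cB\leftarrow\cA\to\cC$ of the kind in the definition of saturation. The pushout $\cB\amalg_\cA\cC$ solves such a problem, and $\cC$ maps to it by a fully faithful motivic equivalence.

Solve all of these problems one after another, taking colimits at limit stages, and repeat the whole process $\kappa$ times. The result $\cK$ is $\kappa^+$-compact and has the same motive as $\cC$. It is saturated, because every functor from a $\kappa$-compact category to $\cK$ factors through one of the $\kappa$ rounds.

Now let $\cK$ and $\cK'$ be saturated, with a given equivalence $\U(\cK)\simeq\U(\cK')=:M$. Both are then objects of $\cX=\Cat\times_{\Mot}(\Mot)_{/M}$. This $\infty$-category has filtered colimits, which are computed in $\Cat$. Enumerate the equivalence classes of objects of $\cK$ and of $\cK'$ by $\kappa$. We construct a continuous chain of spans
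\[
\cK\leftarrow\cA_\alpha\to\cK',\qquad\alpha<\kappa,
\]
in $\cX$, with fully faithful legs and $\kappa$-compact $\cA_\alpha$.

Start with $\cA_0=0$. At a successor stage, enlarge $\cA_\alpha$ to the thick subcategory of $\cK$ generated by $\cA_\alpha$ and the $\alpha$-th object of $\cK$. By Lemma~\ref{lem:extension}, the right leg extends to it as a morphism in $\cX$. Then do the same with the roles of $\cK$ and $\cK'$ exchanged. In the colimit both legs are fully faithful and essentially surjective. They give an equivalence $\cK\simeq\cK'$ in $\cX$.
\end{proof}

\appendix
\section{Failure of representability over large fields}\label{app:fields}

Let $k$ be a field. As in \cite[Appendix~B]{RSW}, we work with dualizable $k$-linear categories, and the role of Karoubi sequences is played by cofiber sequences along fully faithful functors. By \cite[Theorem~B.6]{RSW}, the universal finitary localizing invariant $\U_k$ is a Dwyer--Kan localization onto its target $\mathcal M_k$. The unit of $\mathcal M_k$ is compact and corepresents K-theory; see \cite{HSS,Efimov}.

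\begin{thm}\label{thm:fields}
Let $k$ be algebraically closed of cardinality at least $\aleph_2$. There is a half-exact functor from dualizable $k$-linear categories to $\Ab$ which preserves filtered colimits but is not $\pi_0$ of a finitary localizing invariant with values in spectra.
\end{thm}

This includes $k=\mathbf C$ if the continuum hypothesis fails.

\begin{proof}
Say that a stable presentable $\infty$-category has property (A) if every homological functor on it which preserves filtered colimits is $\pi_0$ of a colimit-preserving functor to spectra. This property passes to retracts along colimit-preserving functors. If the theorem were false, $\mathcal M_k$ would have property (A), because $\U_k$ is a localization. We construct a retract which does not have it.

Let $E$ be an elliptic curve over $k$ with transcendental $j$-invariant, so that $\mathrm{End}(E)=\mathbf Z$. The vector space $V=E(k)\otimes\Q$ has dimension at least $\aleph_2$. Consider the hereditary algebra
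\[
\Lambda=\begin{pmatrix}\Q&V\\0&\Q\end{pmatrix}\cong\Lambda^\op .
\]

The motive $\U_k(E)$ is compact, and its endomorphism ring spectrum is $\K(E\times E)$, which is connective. So $\Mod(\K(E\times E)\otimes\Q)$ is a retract of $\mathcal M_k$. The Chern character identifies $\K_0(E\times E)\otimes\Q$ with the graded ring of rational Chow correspondences of $E$. The projectors onto the summands $\mathbf 1$ and $\mathfrak h^1$ of the Chow motive of $E$ define two compact modules. Let $R$ be the endomorphism ring spectrum of their sum. It is a connective $\Q$-algebra, and $\Mod(R)$ is again a retract of $\mathcal M_k$.

With $N=\mathbf 1\oplus\mathfrak h^1$ we have $\pi_0R=\bigoplus_d\Hom(N,N(d))$, computed in rational Chow motives. The terms with $d<0$ vanish. In degree zero, both summands have endomorphism ring $\Q$, while $\Hom(\mathbf 1,\mathfrak h^1)=0$ and $\Hom(\mathfrak h^1,\mathbf 1)=V$. Projection to degree zero thus gives a ring map $R\to\Lambda$. It has a section, because the two summands define a map $\Q\times\Q\to R$ and $\Lambda$ is a tensor algebra over $\Q\times\Q$. Hence $\Mod(\Lambda)$ is a retract of $\mathcal M_k$.

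By a theorem of Christensen, Keller and Neeman \cite[Theorem~2.13]{CKN}, if a hereditary ring has pure global dimension greater than $2$, then some cohomological functor on its perfect complexes is not the restriction of a representable functor. For the ring $\Lambda^\op$, this is a homological functor on $\Mod(\Lambda)^\omega$ which is not $\pi_0$ of an exact functor to spectra. Its extension by filtered colimits violates (A). It remains to bound the pure global dimension of $\Lambda$ from below.

Pure global dimension cannot increase along a ring epimorphism $A\to B$. Indeed, $B\otimes_A-$ preserves pure exact sequences and pure projective modules, and it fixes $B$-modules. Inverting one basis vector of $V$ gives a ring epimorphism $\Lambda\to M_2(\Q\langle X\rangle)$ with $|X|\geq\aleph_2$. The free algebra $\Q\langle X\rangle$ surjects onto $F\langle x,y\rangle$, where $F$ is a field of characteristic zero and cardinality $\aleph_2$. The latter algebra has pure global dimension $3$ by Baer and Lenzing \cite{BL}.
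\end{proof}

\end{document}
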